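# Nielsen realization fails for every nontrivial finite group, even in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every nontrivial finite group $G$ and every $n\ge4$, we construct a closed smooth aspherical $n$-manifold $M$ with centreless fundamental group and an embedding $G\subset\mathrm{Out}(\pi_1M)$, such that no nontrivial element of $G$ is induced by a periodic homeomorphism. For $n=4$ the fundamental group is word hyperbolic. For $n=8,12,16,\dots$ the manifold can be given sectional curvature arbitrarily close to $-1$. This settles negatively the odd-order case and the negatively curved case of the generalized Nielsen realization problem, and answers a question of Farrell and Lafont.

## 1. Introduction

Let $M$ be a closed aspherical manifold whose fundamental group $\pi$ has trivial centre. The *generalized Nielsen realization problem* asks whether every finite subgroup of $\mathrm{Out}(\pi)$ comes from a group of homeomorphisms of $M$ isomorphic to it. Farrell and Lafont [FL, Question 2] asked this for an involutive automorphism of the fundamental group of a closed negatively curved Riemannian manifold.

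### Previous results

The answer is yes for surfaces (Kerckhoff [Ke]) and for real hyperbolic manifolds of dimension at least three (Mostow rigidity). In high dimensions it is also yes in the following cases.

* $M$ is negatively curved and the associated extension of $\pi$ is torsion-free (Farrell–Jones; see [DL]).
* $\pi$ is hyperbolic, the group is $C_p$ with $p$ an odd prime, and the expected fixed set is finite (Davis–Lück [DL], Hilman–Kirstein–Kremer [HKK]).
* $M^n$ is oriented, $n\ge6$, $\pi$ is hyperbolic, the group is $C_p$ with $p$ an odd prime, and the homotopy fixed set $M^{hC_p}$ is homotopy equivalent to a PL manifold of dimension at most $(n-2)/2$ (Kremer [Kr], 2026).

Block and Weinberger [BW] found counterexamples for the group of order two, using 2-primary UNil obstructions. Davis and Lück record that no counterexample was known with $M$ negatively curved, or even with $\pi$ hyperbolic. The UNil obstructions vanish for groups of odd order, and that case is posed in [HKK, Question 1.1]. The negatively curved examples of [FJ] obstruct only *smooth* realization.

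### New results

Call $\alpha\in\mathrm{Out}(\pi_1M)$ *realizable* if there are a closed topological manifold $M'$, a homotopy equivalence $M\to M'$, and a finite-order homeomorphism of $M'$ inducing $\alpha$. No tameness is required of the homeomorphism.

**Theorem A.** *Let $G$ be a nontrivial finite group and let $n\ge4$. There are a closed orientable smooth aspherical $n$-manifold $M$ with centreless fundamental group and an embedding $G\subset\mathrm{Out}(\pi_1M)$ such that no nontrivial element of $G$ is realizable. If $n=4$, then $\pi_1M$ can be chosen word hyperbolic.*

**Theorem B.** *Let $G$ be a nontrivial finite group, let $n\ge8$ be divisible by four, and let $\varepsilon>0$. There are a closed orientable Riemannian $n$-manifold $M$ with sectional curvatures in $[-1-\varepsilon,-1]$ and an embedding $G\subset\mathrm{Out}(\pi_1M)$ such that no nontrivial element of $G$ is realizable.*

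*If $G=C_p$ with $p$ prime, then $G$ lifts to $\mathrm{Aut}(\pi_1M)$, and $M^{hC_p}$ is homotopy equivalent to a closed PL manifold of dimension $n/2$.*

The case $G=C_2$ answers the question of Farrell and Lafont. The case of odd $p$ answers the question of [HKK], and shows that the bound $(n-2)/2$ in Kremer's theorem cannot be raised to $n/2$. We do not obtain negatively curved Riemannian examples in the remaining dimensions.

**Corollary C.** *For every prime $p$ there is a hyperbolic group $\Gamma$ with sphere boundary that acts properly and cocompactly on no contractible manifold without boundary, although a normal subgroup of index $p$ is the fundamental group of a closed negatively curved Riemannian manifold.*

Indeed, take $\Gamma=\pi_1M\rtimes C_p$ from Theorem B. Dividing such an action by $\pi_1M$ would realize $C_p$. So the Manifold Model Question of [DL] has a negative answer for hyperbolic groups.

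### The idea

Different components of the fixed set of a periodic map are disjoint. On an aspherical manifold, Smith theory shows that they carry the $p$-adic homology of the corresponding fixed subgroups. So classes coming from different fixed subgroups must have intersection number zero (§2).

To violate this, we build a manifold $Z$, homotopy equivalent to a graph, with a $G$-action on $\partial Z$ that extends over $Z$ up to homotopy but has *linked* fixed spheres (§§3–4). We then implant $Z$ in a closed manifold.

Theorem A uses Davis's reflection trick (§5). Its four-dimensional use follows the pattern of [DHHRS]. Theorem B uses Ontaneda's relative Riemannian hyperbolization (§6). The general plan of closing up an exotic boundary action to an aspherical manifold goes back to [BW], but our obstruction is different.

## 2. The obstruction

We use two classical theorems.

* **Borel** [CR]. A finite group acting effectively on a closed aspherical manifold with centreless fundamental group $\pi$ injects into $\mathrm{Out}(\pi)$.
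* **Smith** [Br, III.7]. If $C_p$ acts on a finite-dimensional contractible metrizable space, then the fixed set has the mod $p$ Čech cohomology of a point.

**Proposition 2.1.** *Let $M$ be a closed oriented aspherical manifold with centreless fundamental group $\pi$. Let $Y\simeq M$ be a compact ANR with an action of a group $C=\langle g\rangle$ of prime order $p$. Suppose that:*

1. *there is an equivariant map $r:Y\to\Theta$ to a graph on whose edges $C$ acts freely;*
2. *$Y^C$ contains closed connected oriented manifolds $F_1,F_2$, with $\dim F_1+\dim F_2=\dim M$, which $r$ maps to two distinct vertices;*
3. *the intersection number of $[F_1],[F_2]\in H_*(Y)=H_*(M)$ is nonzero.*

*Then $g_*\in\mathrm{Out}(\pi)$ is not realizable.*

**Proof.** *Step 1: two automorphisms.* Choose a component $\tilde F_i$ of the preimage of $F_i$ in the universal cover $\tilde Y$. Let $g_i$ be the lift of $g$ that fixes it pointwise. Conjugation by $g_i$ is an automorphism $\alpha_i$ of $\pi$ that represents $g_*$ and satisfies $\alpha_i^p=1$. Let $\Lambda_i$ be its fixed subgroup. A deck transformation preserving $\tilde F_i$ commutes with $g_i$, so $\pi_1F_i$ maps into $\Lambda_i$.

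The lifts $g_1,g_2$ are not conjugate under $\pi$. Otherwise a single lift would fix points over both $F_1$ and $F_2$. There would then be a path $c$ from $F_1$ to $F_2$ with $gc\simeq c$ rel endpoints. The unique reduced edge path homotopic to $rc$ would be nonconstant and fixed by $g$, contrary to (1).

Since $\pi$ is centreless, a lift of $g$ is determined by the automorphism it induces. Hence $\alpha_1$ and $\alpha_2$ are not conjugate by an inner automorphism.

*Step 2: two disjoint compact sets.* Suppose a finite-order homeomorphism $f$ of a closed manifold $M'\simeq M$ induces $g_*$. By Borel's theorem, $f^p=\mathrm{id}$. Let $f_i$ be the lift of $f$ that induces $\alpha_i$. Then $f_i^p$ is a central deck transformation, so $f_i^p=\mathrm{id}$. By Smith's theorem, $E_i=\mathrm{Fix}(f_i)\subset\tilde M'$ is mod $p$ acyclic. Let $K_i$ be its image in $M'$.

Distinct lifts of $f$ have disjoint fixed sets, and each such set is open in the preimage of $\mathrm{Fix}(f)$. Their images, indexed by $\pi$-conjugacy classes of lifts, therefore partition $\mathrm{Fix}(f)$ into open and closed subsets. By Step 1, $K_1$ and $K_2$ are disjoint compact sets. Moreover, $E_i\to K_i$ is a regular covering with group $\Lambda_i$.

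Put $M_i=\tilde M'/\Lambda_i$. Comparing the Cartan–Leray spectral sequences of $E_i\to K_i$ and $\tilde M'\to M_i$ shows that the inclusion $K_i=E_i/\Lambda_i\subset M_i$ induces an isomorphism in mod $p$ Čech cohomology. By the five lemma,
$$H^*(M_i;\mathbb Z/p^j)\xrightarrow{\ \cong\ }\check H^*(K_i;\mathbb Z/p^j)\qquad\text{for all }j\ge1.\tag{2.1}$$

*Step 3: the intersection number.* Choose disjoint open neighbourhoods $U_i$ of $K_i$ in $M'$. Fix $j$ and use coefficients $\kappa=\mathbb Z/p^j$. Let $x_i\in H_*(M';\kappa)$ be the image of $[F_i]$. By Step 1, it comes from $H_*(M_i;\kappa)$.

We claim that $x_i$ also comes from $H_*(U_i;\kappa)$. The ring $\kappa$ is self-injective, so $H^*(-;\kappa)=\mathrm{Hom}(H_*(-;\kappa),\kappa)$. Also, homomorphisms to $\kappa$ separate the elements of any $\kappa$-module. If the claim failed, there would thus be a class $\xi\in H^*(M';\kappa)$ with $\xi|_{U_i}=0$ and $\langle\xi,x_i\rangle\ne0$. But $\xi$ then vanishes on $K_i$, so its pullback to $M_i$ vanishes by (2.1). This gives $\langle\xi,x_i\rangle=0$, a contradiction.

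Since $U_1\cap U_2=\emptyset$, we conclude that $x_1\cdot x_2=0$ in $\kappa$. A homotopy equivalence of closed orientable manifolds preserves intersection numbers up to sign. So $[F_1]\cdot[F_2]$ is divisible by $p^j$ for every $j$, contradicting (3). ∎

**Consequence 2.2.** *Suppose a finite group $G$ acts on $Y$, and the hypotheses of Proposition 2.1 hold for every subgroup of prime order. Then $G\to\mathrm{Out}(\pi)$ is injective, and no nontrivial element of $G$ is realizable.*

This holds because the identity is realizable, and so is every power of a realizable element.

## 3. Periodic links

From now on $k\ge2$ is even, so linking numbers of $(k-1)$-cycles in dimension $2k-1$ are symmetric. Let $C$ have prime order $p$. Let it act on $\mathbb R^k\oplus\mathbb C^{k/2}$, trivially on the first summand and by multiplication by the $p$-th roots of unity on the second. The action preserves orientation. On the unit sphere $S^{2k-1}$ it is free outside the fixed sphere $S=S^{k-1}$.

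**Lemma 3.1.** *There is a smoothly embedded oriented $(k-1)$-sphere $a\subset S^{2k-1}\setminus S$ such that:*

1. *the translates $ga$, for $g\in C$, are disjoint and have pairwise linking numbers zero;*
2. *$d=\mathrm{lk}(a,S)$ is nonzero;*
3. *if $k\ge4$, the link $\bigcup_g ga$ is trivial; if $k=2$, all its proper sublinks are trivial.*

Here *trivial* means that the components bound disjoint smooth discs. The discs need not be permuted by $C$.

**Proof.** *The case $k\ge4$.* By general position, perturb the unit sphere of $\mathbb C^{k/2}$ to a sphere $a_0$ disjoint from its translates. Orient it so that $\mathrm{lk}(a_0,S)=1$. For a link $A$ disjoint from its translates and for $g\neq1$, put $\lambda_A(g)=\mathrm{lk}(A,gA)$. Then $\lambda_A(g)=\lambda_A(g^{-1})$.

Start with $A$ equal to two nearby parallel copies of $a_0$, so that $\lambda_A=4\lambda_{a_0}$. Take a small ball disjoint from its own translates, from $S$, and from all translates of $A$. In it choose a Hopf pair $u,v$ with linking number $\epsilon=\pm1$. For $h\ne1$, adjoining $u$ and $h^{-1}v$ to $A$ adds $\epsilon(\mathbf 1_h+\mathbf 1_{h^{-1}})$ to $\lambda_A$, where $\mathbf 1_h$ is the indicator function of $h$.

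For each $h\ne1$, do this repeatedly, with signs summing to $-2\lambda_{a_0}(h)$. The result has $\lambda_A=0$ and $\mathrm{lk}(A,S)=2$. Tube its components together along generic arcs to obtain a sphere $a$. This changes neither invariant.

Finally, for $k\ge3$ a smooth link of $(k-1)$-spheres in $S^{2k-1}$ is determined up to isotopy by its pairwise linking numbers (Haefliger [Ha]). So the translates of $a$ form a trivial link.

*The case $k=2$, $p=2$.* Let $\beta=\sigma_1\sigma_2\sigma_3^{-1}$ in the braid group on four strands, and close up $\beta^2$ symmetrically about the axis $S$. The closure has two components, interchanged by $C$. Each is the closure of the two-strand braid $\sigma_1$, so it is unknotted and links $S$ twice. The four crossings between the two components have signs $+,-,+,-$, so their linking number is zero.

*The case $k=2$, $p$ odd.* For a pure $p$-strand braid $\gamma$ and $I\subset\{1,\dots,p\}$, let $\gamma_I$ be the braid formed by the strands in $I$. The map $\gamma\mapsto\gamma_I$ is a homomorphism. We construct a braid $\beta$, whose permutation is a $p$-cycle $\tau$, such that $(\beta^p)_I=1$ for all proper subsets $I$. The closure of $\beta^p$ then has the required properties with $d=1$. In particular, (1) holds because two-component sublinks are proper.

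Start with any $\beta$ inducing $\tau$. Suppose that $(\beta^p)_J=1$ whenever $|J|<m$, where $2\le m<p$. Fix $I$ with $|I|=m$. The braid $\eta=(\beta^p)_I^{-1}$ becomes trivial when any strand is deleted. Form a pure $p$-strand braid $\gamma$ by placing $\eta$ on the strands $I$, in front of the remaining straight strands. Then $\gamma_I=\eta$, and $\gamma_J=1$ for all other $J$ with $|J|\le m$. We have
$$(\gamma\beta)^p=\gamma\,(\beta\gamma\beta^{-1})\cdots(\beta^{p-1}\gamma\beta^{1-p})\,\beta^p .$$

Since $p$ is prime, the $\tau$-orbit of $I$ has $p$ elements. Hence $(\beta^j\gamma\beta^{-j})_I=1$ for $0<j<p$, and so $((\gamma\beta)^p)_I=1$. Conjugating by powers of $\gamma\beta$ gives the same conclusion for every set in the orbit of $I$. For all other $J$ with $|J|\le m$ we have $((\gamma\beta)^p)_J=(\beta^p)_J$.

Replace $\beta$ by $\gamma\beta$, treat the remaining orbits of $m$-element sets in turn, and then increase $m$. ∎

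For $k=2$ and $p=3$ one can use the Borromean rings.

## 4. A homotopy graph with linked fixed spheres on its boundary

**Proposition 4.1.** *Let $G$ be a nontrivial finite group and let $k\ge2$ be even. There is a finite connected $G$-graph $\Theta$, not a tree, on whose edges $G$ acts freely. There are also compact connected oriented smooth $2k$-manifolds $W$ and $Z$, with the same connected boundary $N$, such that:*

**(a)** *$G$ acts smoothly on $W$, and there is an equivariant map $\rho:W\to\Theta$.*

**(b)** *$\rho|_N$ extends to a homotopy equivalence $Z\to\Theta$. If $k\ge4$, then $Z$ is a boundary connected sum of copies of $S^1\times D^{2k-1}$.*

**(c)** *For each $C\le G$ of prime order, $W^C$ contains disjoint properly embedded $k$-discs $P_1,P_2$ which $\rho$ maps to distinct vertices. Their boundaries $S_1,S_2$ satisfy*
$$[S_2]=\ell\, m_{S_1}\quad\text{in }H_{k-1}(N\setminus S_1),$$
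*where $m_{S_1}$ is a meridian of $S_1$ and $\ell$ is a nonzero integer. If $G=C$, then $W^C=P_1\sqcup P_2$.*

**Proof.** *Step 1: a handlebody.* For each subgroup $C$ of prime order, take two copies $B_1,B_2$ of the unit ball of the representation in §3, and form $G\times_C(B_1\sqcup B_2)$. Let $P_i$ be the fixed disc of $B_i$. Let $a\subset\partial B_1$ and $a'\subset\partial B_2$ be copies of the sphere of Lemma 3.1.

Attach a free $G$-orbit of 1-handles, one of which joins $B_1$ to $B_2$. After doing this for every $C$, attach further free orbits of 1-handles to make the union connected. Attach all handles compatibly with the $G$-invariant orientation, along small discs that miss the fixed spheres and all translates of the spheres $a,a'$.

Call the resulting $G$-handlebody $Z_0$. Collapsing balls to vertices and 1-handles to edges gives an equivariant homotopy equivalence $\rho_0:Z_0\to\Theta$. The graph $\Theta$ has multiple edges, so it is not a tree.

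*Step 2: the manifold $W$.* Fix $C$, of order $p$. Let $\mu$ be a small meridian of $a$. Tube $a'$ to $\mu$ along a generic arc that runs once over the chosen 1-handle from $B_2$ to $B_1$. Call the resulting sphere $b$. If $a$ is ignored, $b$ is isotopic to $a'$.

Both $a$ and $b$ therefore bound discs in $\partial Z_0$, and we give them the framings induced by such discs. For $k=2$ these are the zero framings. Transport the framings by $G$.

The framing of each translate agrees with the one induced by *any* spanning disc. For $k=2$ this is clear. For $k\ge4$, two spanning discs pushed to opposite sides of $S^{2k-1}\subset S^{2k}$ form an embedded $k$-sphere. The difference of the framings is the clutching function of its normal bundle, and this bundle is trivial by Kervaire's theorem [Kv]. In this case we will only use the statement for translates of $a$.

Let $\mathcal L\subset\partial Z_0$ be the framed link consisting of all $G$-translates of $a$ and $b$, for all $C$. The group $G$ permutes its components freely. Attach $k$-handles equivariantly along $\mathcal L$ to obtain $W$, and put $N=\partial W$. The attaching spheres are null-homotopic, so $\rho_0$ extends to an equivariant map $\rho$. No fixed points have been added. This proves (a), and all of (c) except the formula.

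*Step 3: the linking formula.* All the spheres under consideration are null-homologous in $\partial Z_0$, so their linking numbers there are defined. Orient $\mu$ so that $\mathrm{lk}(a,\mu)=1$. For $g,h\in C$ we have
$$\mathrm{lk}(ga,hb)=\delta_{gh},\qquad \mathrm{lk}(ga,ha)=0,\qquad \mathrm{lk}(ga,S_1)=\mathrm{lk}(gb,S_2)=d .$$
When $g=h$, the second equation refers to the framing. All other linking numbers of $ga$ or $S_2$ with components of $\mathcal L\cup S_1$ vanish.

In the complement of $\mathcal L\cup S_1$, a cycle that bounds in $\partial Z_0$ is homologous to the sum of the meridians weighted by its linking numbers. Thus
$$[S_2]=d\sum_{g\in C}m_{gb},\qquad [\text{longitude of }ga]=m_{gb}+d\,m_{S_1}.$$
The longitudes bound discs in $N\setminus S_1$. Hence $[S_2]=-pd^2\,m_{S_1}$ there, which proves (c).

*Step 4: a second filling of $N$.* We use the standard dotted-circle construction. Suppose a sublink of $\mathcal L$ bounds disjoint discs in $\partial Z_0$. Push these discs into $Z_0$ and remove their tubular neighbourhoods, obtaining $Z_1\subset Z_0$. Then $Z_1$ is diffeomorphic to $Z_0$ with one trivial $(k-1)$-handle added for each disc. Its boundary is the result of surgery on the sublink with the disc framings.

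Attach $k$-handles to $Z_1$ along the remaining components of $\mathcal L$. The result is a manifold $Z$ with boundary $N$.

The link $\mathcal L$ is a union of clusters $x\{ga,gb:g\in C\}$, one for each $C$ and each coset $xC$. Different clusters involve different balls and 1-handles. We describe the sublink in one cluster, and treat every cluster in the same way.

*Suppose $k\ge4$.* Take the sublink $\{ga:g\in C\}$, with disjoint spanning discs $\Delta_g\subset\partial B_1$ that miss the feet of the 1-handles. We may fix these discs before choosing $b$. The meridian $\mu$ is small, and generic arcs miss the discs because $1+k<2k-1$. So $gb$ meets $\Delta_g$ transversely in one point and misses the other discs.

The belt sphere of the $(k-1)$-handle associated with $ga$ is $\Delta_g$, capped off inside the surgered region. The $k$-handles along the spheres $gb$ therefore cancel the $(k-1)$-handles. Thus $Z\cong Z_0$, and both inclusions $Z_0\supset Z_1\subset Z$ induce isomorphisms on $\pi_1$.

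*Suppose $k=2$.* Take the sublink $\{ga:g\ne1\}\cup\{b\}$. Shrink the band of $b$, pulling a finger of $a$ along it. This isotopy moves no other component. It turns $b$ into $a'$, and it turns $a$ into a band sum $\hat a$ of $a$ with a meridian of $a'$.

By Lemma 3.1, our sublink is now a trivial link in $\partial B_1$ together with an unknot in $\partial B_2$. Removing the pushed-in discs turns $B_i$ into a manifold $B_i'$. The group $\pi_1B_1'$ is free on meridians of the $ga$ with $g\ne1$. The group $\pi_1B_2'$ is infinite cyclic, detected by linking number with $a'$. The group $\pi_1Z_1$ is the free product of $\pi_1Z_0$ with these groups, taken over all clusters.

For $g\ne1$, the curve $ga'$ is null-homotopic in $B_2'$, since $\mathrm{lk}(ga',a')=0$. So $gb$ is freely homotopic in $Z_1$ to a meridian of $ga$. The 2-handles along these curves kill $\pi_1B_1'$. The curve $a$ then becomes null-homotopic, so the 2-handle along $\hat a$ kills $\pi_1B_2'$.

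All the attaching curves are null-homotopic in $Z_0$, so nothing else is killed. Hence $\pi_1Z\cong\pi_1Z_0$, compatibly with the maps from $\pi_1Z_1$.

We have added equally many 1-handles and 2-handles, so $\chi(Z)=\chi(\Theta)$. A finite 2-complex with free fundamental group is homotopy equivalent to a wedge of circles and 2-spheres [Wa, Proposition 3.3]. By the Euler characteristic, no 2-spheres occur for $Z$. So $Z$ is aspherical.

*Step 5: proof of (b).* In both cases $\rho_0|_{Z_1}$ extends over the handles to a map $Z\to\Theta$, and this is a homotopy equivalence by Step 4. It agrees with $\rho$ on the exterior of $\mathcal L$ in $\partial Z_0$. That exterior is connected, and its fundamental group surjects onto $\pi_1N$. Since $\Theta$ is aspherical, the two maps are homotopic on $N$. Homotopy extension gives (b). ∎

We record two consequences. They hold for any compact oriented topological manifold $Z$ bounded by $N$ over which $\rho|_N$ extends to a homotopy equivalence.

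**(Z1)** Let $Z^\natural$ be the mapping cylinder of $\rho|_N:N\to\Theta$. It is a $G$-space that retracts equivariantly onto $\Theta$, and $Z\simeq Z^\natural$ rel $N$. The cones $cS_i\subset Z^\natural$ from $S_i$ to the vertices $\rho(S_i)$ are disjoint discs, fixed pointwise by $C$.

**(Z2)** Let $D_i\in H_k(Z,S_i)$ be the class corresponding to $cS_i$. Then $D_1\cdot D_2=\pm\ell\ne0$.

To see (Z2), note that $H_k(Z)=0$. So the boundary map $H_k(Z,N\setminus S_1)\to H_{k-1}(N\setminus S_1)$ is injective. By (c), the image of $D_2$ in the first group is $\ell$ times the class of a meridian disc of $S_1$. That disc has intersection number $\pm1$ with $D_1$.

## 5. Proof of Theorem A

Apply Proposition 4.1 with $k=2$. Let $\mathbb T$ be the $(n-4)$-torus with trivial $G$-action, and put $X=Z\times\mathbb T$ and $X^\natural=Z^\natural\times\mathbb T$. Choose a $G$-invariant smooth flag triangulation $L$ of $\partial X=N\times\mathbb T$ in which all the submanifolds $S_1\times\mathbb T$ and $S_2\times\{\mathrm{pt}\}$ are subcomplexes. It exists by [Il] and barycentric subdivision.

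**The manifold.** Let $V$ be the vertex set of $L$, and put $A=(\mathbb Z/2)^V$. For $x\in\partial X$, let $A_x\le A$ be generated by those $v\in V$ whose closed dual cell contains $x$. For all other $x$, put $A_x=0$. Define
$$M=(A\times X)/\!\sim,\qquad Y=(A\times X^\natural)/\!\sim,$$
where $(u,x)\sim(u',x)$ if $u-u'\in A_x$.

This is Davis's reflection trick ([D1], [D2, §11.1]). Since $X$ is aspherical and $L$ is a smooth flag triangulation, $M$ is a closed smooth aspherical manifold. It is oriented by giving adjacent chambers opposite orientations. Its fundamental group is
$$\pi=\ker(\mathcal W\rtimes\Phi\to A).$$
Here $\Phi=\pi_1X$, and $\mathcal W$ is the right-angled Coxeter group of the preimage $\tilde L$ of $L$ in the universal cover of $X$. The homomorphism kills $\Phi$ and sends each vertex of $\tilde L$ to its image in $V$.

**The centre is trivial.** Let $w\varphi$ be central in $\pi$, with $w\in\mathcal W$ and $\varphi\in\Phi$. It commutes with $\Phi$, so $w$ is $\Phi$-invariant. The set of generators occurring in a reduced word for $w$ is then finite and $\Phi$-invariant. Since $\Phi$ is infinite and permutes the generators freely, $w=1$.

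So the centre of $\pi$ lies in $\Phi$. It is also normal in $\mathcal W\rtimes\Phi$. For a generator $s$ we therefore have $s\varphi s=s\,\varphi(s)\,\varphi\in\Phi$. This forces $\varphi(s)=s$, and so $\varphi=1$.

**Non-realizability.** By (Z1), $M\simeq Y$. The group $G$ acts diagonally on $Y$, and the projection $Y\to X^\natural\to\Theta$ is equivariant.

Fix $C\le G$ of prime order. Let $A_1,A_2\le A$ be generated by the vertices of $S_1\times\mathbb T$ and of $S_2\times\{\mathrm{pt}\}$, respectively. Let $F_1,F_2\subset Y$ be the images of
$$A_1\times(cS_1\times\mathbb T)\qquad\text{and}\qquad A_2\times(cS_2\times\{\mathrm{pt}\}).$$
These are the results of the same reflection construction applied to $D^2\times\mathbb T$ and to $D^2$. So they are closed connected orientable manifolds, of dimensions $n-2$ and $2$. They are fixed pointwise by $C$, and they map to distinct vertices of $\Theta$.

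In $M$, their classes are represented by the signed sums of the $A_1$-translates of $D_1\times\mathbb T$ and of the $A_2$-translates of $D_2\times\{\mathrm{pt}\}$. Represent $D_i$ by a singular disc that meets $N$ only in $S_i$. The two cycles then do not meet on chamber boundaries. They have only the identity chamber in common, because $A_1\cap A_2=0$. By (Z2),
$$[F_1]\cdot[F_2]=\pm D_1\cdot D_2\ne0 .$$
Consequence 2.2 now applies.

**Hyperbolicity for $n=4$.** Przytycki and Świątkowski [PŚ, Proposition 2.13] subdivide any 3-dimensional simplicial complex into a flag complex in which every 4-cycle has a diagonal. They use a fixed rule on each simplex. Applied to an invariant barycentric subdivision, the rule gives a $G$-invariant triangulation. Take $L$ of this form.

Let $\Sigma$ be the Davis cube complex of $\mathcal W$. It is simply connected, and its vertex links are copies of $\tilde L$. Replace its cubes by sufficiently small regular hyperbolic cubes. By Gromov's no-square criterion [D2, Appendix I], the resulting spherical metric on $L$ is CAT(1), and hence so is the metric on its cover $\tilde L$. So $\Sigma$ is CAT($-1$), and its 1-skeleton is a hyperbolic graph.

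This graph is *fine*, meaning that each edge lies in only finitely many embedded circuits of each length. Indeed, each edge lies in finitely many squares, and an embedded circuit of length $l$ in a CAT(0) cube complex bounds a disc diagram with at most $l^2$ squares.

The group $\mathcal W\rtimes\Phi$ acts on the graph with finitely many orbits of edges and with edge stabilizers of order at most two. Its vertex stabilizers are the conjugates of $\Phi$. It is therefore hyperbolic relative to $\Phi$ [Bo]. Here $\Phi$ is a finitely generated free group, so $\mathcal W\rtimes\Phi$ is hyperbolic [Os, Corollary 2.41]. Its finite-index subgroup $\pi$ is then hyperbolic too. ∎

## 6. Proof of Theorem B

### 6.1. Hyperbolization

Let $\mathcal H$ denote the strict hyperbolization of Charney and Davis [CD, §7]. We use the following standard properties.

* It assigns a locally CAT($-1$) polyhedron to each finite simplicial complex, functorially for simplicial embeddings.
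* Subcomplexes give locally convex, hence $\pi_1$-injective, subspaces.
* It preserves links naturally, up to subdivision.
* It takes closed connected oriented PL manifolds to closed connected oriented PL manifolds.

It depends on the choice of a hyperbolizing piece.

**Theorem 6.1 (Ontaneda).** *Let $W$ be a smoothly triangulated compact manifold with connected boundary $N$, and suppose $\mathrm{Wh}(\pi_1N)=0$. Let $Q=W\cup\mathrm{cone}(N)$, with cone point $q$. Fix a Riemannian metric $h$ on $N$ and numbers $\delta,T>0$.*

*For a sufficiently large hyperbolizing piece, $\mathcal H(Q)\setminus\{q\}$ has a smooth structure with a product end $N\times(0,t_1+1)$ for some $t_1>T$. The complement of $N\times(0,t_1]$ carries a Riemannian metric that has sectional curvatures within $\delta$ of $-1$ and equals $dt^2+e^{2t}h$ on $N\times(t_1,t_1+1)$.*

This is the point-singularity form of Riemannian hyperbolization. It is established in the proof of Theorem A of [On] and its Addendum (§11 of arXiv:1110.6374). There $N$ is afterwards taken to be almost flat, so that a cusp can be glued along the warped neck. The construction is used for other $N$ in [Be, Theorem 1.1] and [NP]. We glue in a handlebody instead of a cusp.

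### 6.2. The Riemannian manifold

Apply Proposition 4.1 with $k=n/2\ge4$. Since $Z$ is a 1-handlebody, $\pi_1N\cong\pi_1Z\cong\pi_1\Theta$ is free, so its Whitehead group vanishes. Choose an invariant smooth triangulation of $W$ in which the stabilizer of each simplex fixes it pointwise [Il]. Form $Q$ as in Theorem 6.1.

The handlebody $Z$ is the conformal compactification of the quotient of $\mathbb H^n$ by a classical Schottky group. In a suitable collar of $N$, the hyperbolic metric has the form $(dx^2+h_x)/x^2$, where $h_x$ is a family of metrics on $N$ that is smooth up to $x=0$ [GL, §5].

Put $x=e^{-t}$. Choose a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. As in the warping arguments of Gromov–Thurston and Farrell–Jones, replace the metric on the collar by
$$dt^2+e^{2t}h(t),\qquad h(t)=h_{\chi(t-t_0)e^{-t}} .$$
This metric is hyperbolic for $t\le t_0$, and it equals $dt^2+e^{2t}h_0$ for $t\ge t_0+1$.

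For $t\ge t_0$, the difference $h(t)-h_0$ and its derivatives of order at most two are $O(e^{-t_0})$. So the level sets have intrinsic curvature $O(e^{-2t_0})$. Their shape operators are $\mathrm{Id}+O(e^{-t_0})$, with first derivatives $O(e^{-t_0})$. The Gauss, Codazzi and Riccati equations give sectional curvature $-1+O(e^{-t_0})$. Choose $t_0$ so that this is within $\delta$ of $-1$.

Apply Theorem 6.1 with $h=h_0$ and $T=t_0+1$. Truncate the interior of $Z$ at $t=t_1+1$, and glue it to Ontaneda's manifold along the common neck $N\times(t_1,t_1+1)$. The result is a closed Riemannian manifold $M$. After choosing $\delta$ small and rescaling, its curvatures lie in $[-1-\varepsilon,-1]$. In particular, $M$ is aspherical and $\pi=\pi_1M$ is centreless.

### 6.3. The homotopy action

By functoriality, $G$ acts on $\mathcal H(Q)$ and fixes $q$. Let $R$ be the complement of a small open invariant cone neighbourhood of $q$. It is a compact orientable topological manifold. Its boundary is identified with $N$, equivariantly and compatibly with subcomplexes.

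We can write $M=R\cup_NZ'$, where $Z'$ is the union of $Z$ and an h-cobordism. This holds because the region between two nested product neighbourhoods of an end is an h-cobordism, so it is immaterial whether Ontaneda's collar agrees with the cone collar. The manifold $Z'$ is aspherical, and $\pi_1N\to\pi_1Z'$ is an isomorphism. Hence $\rho|_N$ extends to a homotopy equivalence $Z'\to\Theta$, and (Z1) and (Z2) apply to $Z'$. Thus $M$ is orientable and is homotopy equivalent to the $G$-space
$$Y=R\cup_NZ^\natural .$$

There is an equivariant map $R\to W$ extending the identity of $N$. To construct it, induct over the simplices $\sigma\neq q$ of $Q$, mapping $R\cap\mathcal H(\sigma)$ into the simplex $\sigma\cap W$. The extensions exist because the target is convex. They can be chosen one orbit at a time, because the stabilizer of $\sigma$ acts trivially on both $\sigma$ and $\mathcal H(\sigma)$. Composing with $\rho$ on $R$, and using the retraction on $Z^\natural$, gives an equivariant map $r:Y\to\Theta$.

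Fix $C\le G$ of prime order. Let $J_i=P_i\cup\mathrm{cone}(S_i)\subset Q$. This is a PL $k$-sphere fixed pointwise by $C$. Put
$$F_i=(R\cap\mathcal H(J_i))\cup cS_i\subset Y^C .$$
Then $F_i\cong\mathcal H(J_i)$ is a closed connected oriented $k$-manifold, and $r$ maps it to the vertex $\rho(P_i)$.

In $M$, the class $[F_i]$ is represented by $R\cap\mathcal H(J_i)$ capped off with $D_i$. Since $J_1\cap J_2=\{q\}$, the parts lying in $R$ are disjoint. By (Z2),
$$[F_1]\cdot[F_2]=\pm D_1\cdot D_2\ne0 .$$
Consequence 2.2 proves the first assertion of Theorem B.

### 6.4. The case $G=C_p$

A base point in $F_1$ lifts $G$ to $\mathrm{Aut}(\pi)$, and $\Gamma=\pi\rtimes G$ acts on $\tilde Y$. By Proposition 4.1(c), $Y^G=F_1\sqcup F_2$.

Each $F_i$ is aspherical. It is also $\pi_1$-injective in $Y$, because collapsing $\Theta$ to a point maps $Y$ to $\mathcal H(Q)$ and maps $F_i$ homeomorphically onto $\mathcal H(J_i)$.

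By Smith's theorem, each subgroup of order $p$ in $\Gamma$ has a nonempty connected fixed set in $\tilde Y$. This set is therefore a single component of the preimage of $F_1\sqcup F_2$. Conversely, each such component is fixed by exactly one subgroup of order $p$. So there are exactly two conjugacy classes of these subgroups, and their centralizers in $\pi$ are $\pi_1F_1$ and $\pi_1F_2$.

The homotopy fixed set $M^{hC_p}$ is the disjoint union of the classifying spaces of these centralizers (see [Kr, §1]). Hence $M^{hC_p}\simeq F_1\sqcup F_2$, a closed PL manifold of dimension $n/2$. ∎

## 7. The other two questions of Farrell and Lafont

In the same Riemannian setting, Questions 1 and 3 of [FL] ask whether the fixed subgroup of an involution is an integral Poincaré duality group, and whether its fixed set at infinity is an ANR. Both answers are negative. This needs only a direct combination of [FL] and [On], which we record for completeness.

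The example in [FL, Theorem 2.2] is the strict hyperbolization of a PL sphere with a simplicial involution. Identify that sphere with the boundary of a simplex, and choose a linear subdivision on which the involution is simplicial. Radial projection makes this a smooth triangulation of the round sphere; the involution need not be smooth. By the Main Theorem of [On] and its Addendum, the hyperbolization with a large piece is homeomorphic to a closed negatively curved Riemannian manifold.

By the proof of [FL, Theorem 2.2], the fixed subgroup $\Lambda$ has $H^*(\Lambda;\mathbb Z\Lambda)$ not finitely generated, so it is not an integral Poincaré duality group. The fixed set at infinity is $\partial\Lambda$ [FL, Proposition 2.1]. Its Čech cohomology is not finitely generated, by [BM], so this compact set is not an ANR.
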